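\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Sharp thresholds for displacing Lagrangian links in $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mak and Smith found a link of two displaceable Lagrangian tori in
$S^2_{2B+C}\times S^2_{2a}$ which is non-displaceable when $a<B-C$.
We show that it is non-displaceable exactly when $a\le\min\{B,2B-C\}$, and that
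a component cannot be moved off the link exactly when $a\le\min\{B,2(B-C)\}$.
More generally, we compute the Lagrangian packing number of a component whenever $a\le B$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context and results}

A subset of a symplectic manifold is \emph{displaceable} if some Hamiltonian
diffeomorphism moves it off itself. On a surface such questions are decided by area.
Write $S^2_\alpha$ for the sphere of area $\alpha$, and let $L_0,L_1\subset S^2_{2B+C}$
be circles bounding disjoint discs of area $B$. One of them can be moved off
$L_0\sqcup L_1$ exactly when $C>B$, and the whole link is displaceable exactly when $C>2B$.

Now multiply by the equator $E\subset S^2_{2a}$. Set
\[
M=S^2_{2A}\times S^2_{2a},\qquad 2A=2B+C,\qquad \cL_i=L_i\times E,\qquad \cL=\cL_0\sqcup\cL_1 .
\]
The tori $\cL_i$ enclose no volume. Nonetheless, Mak and Smith \cite{MS} proved,
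by Floer theory in the symmetric square of $M$, that neither can be moved off $\cL$
when $a<B-C$. The packing obstruction of Polterovich and Shelukhin \cite{PS} shows
that $\cL$ remains non-displaceable for $a<B-C/2$. In the other direction,
Dimitroglou Rizell observed that $\cL$ is displaceable when $a>B$ (see \cite{HM}),
and Hicks and Mak \cite{HM} move one component off $\cL$ when $a>2(B-C)$.
Our main theorem closes both gaps.

\begin{thm}\label{t:link}
Let $a,B,C>0$.
\begin{enumerate}
\item We have $\phi(\cL_i)\cap\cL\neq\emptyset$ for all $\phi\in\Ham(M)$ and $i=0,1$
if and only if $a\le\min\{B,\,2(B-C)\}$.
\item The link $\cL$ is non-displaceable if and only if $a\le\min\{B,\,2B-C\}$.
\end{enumerate}
\end{thm}

The obstructions in both parts are new, as is the displacement of $\cL$ for
$2B-C<a\le B$. They come from the solution of a packing problem.
Let $\cT_B\subset M$ be the product of $E$ with a circle bounding a disc of area $B\le A$.

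\begin{thm}\label{t:pack}
Let $a\le B\le A$ and $k\ge2$. Then $M$ contains $k$ pairwise disjoint Hamiltonian
images of $\cT_B$ if and only if
\begin{equation}\label{e:main}
kB<2A+(k-2)\frac a2 .
\end{equation}
\end{thm}

The \emph{packing number} of $\cT_B$ is the supremum of the numbers of pairwise
disjoint Hamiltonian images. Rearranging \eqref{e:main} gives:

\begin{cor}\label{c:pack}
For $a\le B\le A$, the packing number of $\cT_B$ is
$\left\lceil\frac{4A-2a}{2B-a}\right\rceil-1$.
\end{cor}

The previous obstruction \cite{PS} was $kB\le 2A+(k-2)a$, which is vacuous at $B=a$.
Brendel and Kim \cite{BK} showed that the packing number is infinite for almost every
$B<a$, and left the case $B=a$ open. Corollary \ref{c:pack} settles that case.
We do not determine the remaining packing numbers with $B<a$.

\begin{rmk}
Hind and Kerman \cite[\S1]{HK2} construct packings of this kind in polydiscs, and ask
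how far rigidity persists there beyond the range of \cite{PS}. Theorem \ref{t:pack}
doubles that range, subject to $a\le B$. A remark in their paper deduces from
\cite{BK} that the bound of \cite{PS} is optimal in $S^2\times S^2$; however, the
infinite packings of \cite{BK} apply to $\cT_B$ only when $B<a$.
\end{rmk}

\subsection{Idea of proof}

The obstruction is an area count in which a region may have slightly negative area.
Given disjoint Hamiltonian images of $\cT_B$, we find in Section \ref{s:fib} a fibration
$M\to S^2$ by symplectic spheres which maps the tori to disjoint circles.
This extends results for monotone tori of Dimitroglou Rizell, Goodman and Ivrii \cite{DGI},
and of Hind and Kerman \cite{HK1}; see \cite{HK2} for a version in polydiscs.
The hypothesis $a\le B$ takes the place of monotonicity.

Each region $R$ cut out by the circles has a signed area $\cA(R)$. These areas add up
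to $2A$, and every circle bounds a disc of area $B$. In Section \ref{s:qm} we show that
a region with $m\ge2$ boundary circles satisfies
\[
\cA(R)>-(m-2)D,
\]
where $D$ is the defect of a quasimorphism built from the Floer theory of $E\subset S^2_{2a}$.
Averaging the two spectral invariants of $E$ gives $D\le a/2$, and \eqref{e:main} follows.

Section \ref{s:con} gives the matching construction. It combines $k-2$ copies of a local
move, each of which saves area almost $a/2$. The move is a version of that of Hicks and
Mak, written with product Hamiltonians as in \cite{HK1,HK2}.
No virtual perturbation theory is used in the paper.

\subsection{Displacement by probes}

We recall Dimitroglou Rizell's observation, recorded in \cite{HM}.

\begin{lem}\label{l:probe}
If $a>B$, then $\cL$ is displaceable.
\end{lem}

\begin{proof}
The link lies over the points $(\pm C/2,0)$ of the moment rectangle $[-A,A]\times[-a,a]$.
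The probe entering at $(A,B)$ in direction $(-1,-1)$ reaches $(C/2,0)$ after affine length
$B$, and continues for a further length $\min\{a,B+C\}>B$. By \cite[Lemma 2.4]{Mc2}, the
fibre over $(C/2,0)$ is displaced by an isotopy supported near the preimage of the probe.
The opposite probe is disjoint from this one and displaces the other component.
\end{proof}

\section{Spectral invariants and symplectic fibrations}\label{s:qm}

\subsection{A quasimorphism with small defect}

Let $\sigma$ be the area form on $S^2_{2a}$. Our convention is $\iota_{X_H}\sigma=dH$,
and $\phi_H^t$ is the flow of $H$. Identify two time-dependent Hamiltonians if they define
the same element of $\widetilde{\Ham}(S^2_{2a})$ and have the same integral over
$[0,1]\times S^2$. The classes form a group $\cG\cong\widetilde{\Ham}\times\R$.
Write $g\ge h$ if $gh^{-1}$ is represented by a non-negative Hamiltonian. This relation is
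transitive and invariant under left and right multiplication.

The equator is monotone, and its Maslov $2$ discs have area $a$. Its quantum homology over
$\Z/2$ has one non-zero element $e_j$ in each degree $j\in\Z$, with $e_1=[E]$,
$e_0=[\mathrm{pt}]$ and $e_i*e_j=e_{i+j-1}$ \cite{BC}.
Let $\ell_j:\cG\to\R$ be the spectral invariant of $e_j$.

\begin{thm}[Leclercq--Zapolsky \cite{LZ}]\label{t:LZ}
The functions $\ell_j$ satisfy:
\begin{enumerate}
\item $\ell_{j+2}=\ell_j+a$;
\item $\ell_{i+j-1}(gh)\le\ell_i(g)+\ell_j(h)$;
\item $\ell_0(g^{-1})=-\ell_1(g)$;
\item $\ell_j(g)\ge\ell_j(h)$ if $g\ge h$;
\item if $H_t|_E$ is a constant $c(t)$ for each $t$, then $\ell_0([H])=\ell_1([H])=\int_0^1c\,dt$.
\end{enumerate}
\end{thm}

\begin{lem}\label{l:defect}
There is a homogeneous, conjugation-invariant, monotone function $\zeta:\cG\to\R$ with
\[
|\zeta(gh)-\zeta(g)-\zeta(h)|\le a/2,
\]
and with $\zeta([H])=\int_0^1c\,dt$ whenever $H_t|_E=c(t)$.
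\end{lem}

\begin{proof}
Put $\ell=(\ell_0+\ell_1)/2$. Add the four inequalities (2) with $i,j\in\{0,1\}$.
Since $\ell_{-1}=\ell_1-a$, the result is
\[
4\ell(gh)-a\le4\ell(g)+4\ell(h).
\]
By (3), $\ell(g^{-1})=-\ell(g)$. Applying the inequality to $h^{-1}g^{-1}$ as well, we get
$|\ell(gh)-\ell(g)-\ell(h)|\le a/4$. Let $\zeta(g)=\lim_n\ell(g^n)/n$.
The homogenisation of a quasimorphism is conjugation-invariant and has at most twice the
defect \cite[Corollary 2.59]{Ca}. The remaining claims follow from (4) and (5).
\end{proof}

\subsection{The area of a region}

Let $\pi:P\to R$ be a sphere bundle over a compact surface, and let $\omega$ be a symplectic
form on $P$ for which the fibres are symplectic of area $2a$. This orients $R$.
A Lagrangian torus is \emph{fibred} over an embedded circle $\gamma\subset R$ if it is a
circle subbundle of $\pi^{-1}(\gamma)$ which bisects the area of every fibre (cf.\ \cite{CS}).

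Suppose that $R$ is a sphere with $m$ holes, with a fibred torus over each boundary circle.
For a section $s$ with boundary on these tori, let $\mu^v(s)$ be the Maslov index of the
vertical tangent bundle along $s$, and set
\[
\cA(R)=\omega(s)-\tfrac a2\,\mu^v(s).
\]

\begin{prop}\label{p:area}
The number $\cA(R)$ is independent of $s$. If $m\ge2$, then $\cA(R)>-(m-2)a/2$.
\end{prop}

\begin{proof}
The group of symplectomorphisms of $S^2$ retracts onto $SO(3)$, and the stabiliser of a
hemisphere retracts onto $SO(2)$. Since $\pi_1SO(2)\to\pi_1SO(3)$ is onto, there is a
fibrewise symplectic trivialisation $P=R\times S^2_{2a}$ in which the tori are
$\partial R\times E$. Then $\omega=\sigma+d\Theta$, where $\Theta$ is a one-form on $R$
with values in $C^\infty(S^2)$. A path $\gamma$ in $R$ defines an element
$[\Theta(\dot\gamma)]\in\cG$, and concatenation corresponds to multiplication.

Let $g_1,\dots,g_m$ be the elements defined by the oriented boundary circles.
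The Lagrangian condition says that their Hamiltonians restrict to constants $c_j(t)$ on $E$.
A section is a map $f:(R,\partial R)\to(S^2,E)$, and monotonicity of $E$ gives
$\int f^*\sigma=\frac a2\mu^v$. By Stokes' theorem and Lemma \ref{l:defect},
\begin{equation}\label{e:sum}
\cA(R)=\sum_j\int c_j\,dt=\sum_j\zeta(g_j).
\end{equation}
This proves the first claim.

For the second we use the standard relation between curvature and holonomy
(cf.\ \cite[Chapter 9]{Po}). Cut $R$ into a disc along arcs from a base point.
This gives a map $[0,1]^2\to R$ which nowhere reverses orientation, sends three sides to
the base point, and sends the side $\{s=1\}$ to a product of conjugates of the boundary
circles. Write the pullback of $\Theta$ as $F\,ds+H\,dt$. The condition $\omega^2>0$ gives
\[
\kappa:=\partial_sH-\partial_tF-dF(X_H)\ge0 .
\]
Let $\phi_{s,t}$ be the flow in $t$ of $H_{s,t}$. The path $s\mapsto\phi_{s,1}$ is generated
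by the Hamiltonian $K_s$ with
\[
K_s\circ\phi_{s,1}=\int_0^1\partial_sH\circ\phi_{s,t}\,dt=\int_0^1\kappa\circ\phi_{s,t}\,dt\ \ge0,
\]
where the second equality holds because $F$ vanishes at $t=0,1$. The Hamiltonians $K$ and
$H_{1,\cdot}$ generate homotopic paths and have the same integral. So, after conjugating
and reordering the $g_j$, we have $g_1\cdots g_m\ge1$. Hence
\[
-\zeta(g_m)\le\zeta(g_1\cdots g_{m-1})\le\sum_{j<m}\zeta(g_j)+(m-2)\frac a2 ,
\]
and \eqref{e:sum} gives the weak inequality. To make it strict, subtract from $\omega$ a
small multiple of an area form on $R$. This preserves the hypotheses and decreases $\cA(R)$.
\end{proof}

\section{Fibring a Lagrangian link}\label{s:fib}

The aim of this section is the following result.

\begin{thm}\label{t:fib}
Let $\Lambda_1,\dots,\Lambda_k\subset M$ be disjoint tori, with $\Lambda_j$ Hamiltonian
isotopic to $\cT_{B_j}$ and $a\le B_j\le A$. There is a fibration $\pi:M\to S^2$ by
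symplectic spheres of area $2a$ in which the $\Lambda_j$ are fibred over disjoint circles
$\gamma_j$. The two discs bounded by $\gamma_j$ have $\cA=B_j$ and $\cA=2A-B_j$.
\end{thm}

\subsection{Punctured curves}

Let $F=[\mathrm{pt}\times S^2]$, and let $\beta_\pm\in H_2(M,\cT_B)$ be the classes of the two
hemispheres of a fibre, so that $\beta_++\beta_-=F$. Let
$F_{\rm in},F_{\rm out}\in H_2(M\setminus\cT_B)$ be the classes of fibres over points
inside and outside the disc of area $B$. For $\beta\in H_2(M,\cT_B)$ we have
\begin{equation}\label{e:area}
\omega(\beta)=\tfrac a2\mu(\beta)+(B-a)\,\beta\cdot F_{\rm in}+(2A-B-a)\,\beta\cdot F_{\rm out},
\end{equation}
as one checks on the four standard discs, which generate. The last two coefficients are
non-negative when $a\le B\le A$.

Near $\cT_B$ we use action-angle coordinates $(q,p)\in\R^2/\Z^2\times\R^2$ with
$\omega=dp\wedge dq$. The disc of area $B$ lies in $\{p_1\le0\}$, and the hemispheres lie in
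$\{\pm p_2\ge0\}$. We transport these coordinates and classes to each $\Lambda_j$ by a
Hamiltonian diffeomorphism, and fix $\epsilon$ such that the neighbourhoods
$\{|p|\le\epsilon\}$ are disjoint.

For a union $\Lambda$ of some of the tori, let $\cJ(\Lambda)$ be the space of compatible almost
complex structures on $M\setminus\Lambda$ satisfying
\[
J\partial_{q_i}=-|p|\,\partial_{p_i}\qquad\text{for }0<|p|\le\epsilon .
\]
These have negative cylindrical ends, whose closed Reeb orbits are the closed geodesics of
the flat torus. For $c\in S^1$, let $\gamma^\pm_c$ be the simple orbit
$\{q_1=c,\ p/|p|=(0,\pm1)\}$.

A \emph{curve} is a non-constant finite-energy $J$-holomorphic sphere with $l\ge0$ punctures.
It has a class in $H_2(M,\Lambda)$, positive area and even Maslov index.
We use the following standard facts; see \cite{CM,DGI} for this setting.

\begin{enumerate}
\item[(a)] With unconstrained asymptotics, $\ind(u)=l-2+\mu(u)$. If $u$ is a $d$-fold cover of a
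simple curve $v$, then $\ind(u)\ge d\,\ind(v)$ by Riemann--Hurwitz.

\item[(b)] By Stokes' theorem, every curve leaves the neighbourhoods $\{|p|\le\epsilon\}$.
So for generic $J$ all simple curves are Fredholm regular; we then call $J$ \emph{regular}.
Applying the Sard--Smale theorem to pairs of distinct simple curves shows that, at each time in
a generic path, the cokernels of all simple curves have total dimension at most one.

\item[(c)] An immersed plane with $\mu=2$ is regular, also when its asymptotic orbit is
constrained \cite[Theorem 1]{We}. So the nearby planes are parametrised by their asymptotic
orbits and by $J$. They approach their orbits exponentially, as do their derivatives with
respect to the parameters.

\item[(d)] Intersections of distinct simple curves are isolated and positive, and a simple
curve which is a $C^\infty_{\rm loc}$ limit of embedded curves is embedded \cite{Mc1}.

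\item[(e)] Sequences of curves with bounded energy subconverge to holomorphic buildings, also
under neck stretching \cite{BEHWZ}.
\end{enumerate}

Neck stretching takes the following form. Fix a smooth positive function $\varrho$, constant near
$0$, with $\varrho(r)=r$ for $r\ge1$. Given $J\in\cJ(\bigcup\Lambda_i)$, define
$J_j^n\in\cJ(\Lambda_j)$, for large $n$, by replacing $|p|$ with $\varrho(n|p|)/n$ in the
formula for $J$ near each torus other than $\Lambda_j$.

\begin{lem}\label{l:break}
Suppose that $J_n\to J$ in $\cJ(\Lambda_j)$, or that $J_n=J_j^n$. Assume that the cokernels of
the simple $J$-curves have total dimension at most one. Let $u_n$ be embedded $J_n$-planes in
class $\beta_\pm$ of $\Lambda_j$, asymptotic to $\gamma^\pm_{c_n}$. Then at least one of the
following holds.
\begin{enumerate}
\item A subsequence converges, without breaking, to an embedded $J$-plane.
\item There is a regular simple $J$-curve $v$ with $\mu(v)\ge2$ and $\omega(v)<a$.
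If $J$ is regular, $v$ can be taken to be a plane.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to a limit building. It has genus zero and one free negative end, to which we attach a
trivial cylinder. Let $v_1,\dots,v_N$ be the non-constant components of the top level, so that
$\sum\omega(v_i)=a$ and $\sum\mu(v_i)=2$.

Form a bipartite tree whose vertices are the $v_i$ and the $N'$ connected pieces of the rest of
the building; a node joining two of the $v_i$ counts as a piece. Closed geodesics on a flat torus
are not contractible, and constant components are stable. So every piece has valence at least
two, except possibly the one carrying the free end. The number of edges therefore satisfies
$e=N+N'-1\ge2N'-1$, whence $e\le2N-1$. Suppose that $\nu$ of the edges come from nodes rather
than punctures. Then $\nu\ne1$, and (a) gives
\begin{equation}\label{e:ind}
\sum_i\ind(v_i)=(e-\nu)-2N+2\le1-\nu .
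\end{equation}

If $N=1$, then $e=1$. So $v_1$ is a plane, and the remaining piece is a cylinder between
homologous orbits. Such orbits have the same period, so the cylinder is trivial.
The plane has a simple asymptotic orbit, so it is simple, and it is embedded by (d).
This is case (1).

Now let $N\ge2$, so that each $v_i$ has area less than $a$. Suppose first that some simple
$J$-curve has negative index. Then all other simple curves are regular. Some $v_i$ has positive
Maslov index, and it covers a simple curve $v$ with $\mu(v)\ge2$. As $\ind(v)\ge0$, the curve
$v$ is regular, and we are in case (2).

Otherwise every $v_i$ has non-negative index, so $\nu=0$ by \eqref{e:ind}. The tree has a leaf
which does not carry the free end, and this leaf is a plane $v$. Planes have odd index, so
$\ind(v)=1$ by \eqref{e:ind}, that is, $\mu(v)=2$. A multiply covered plane would have
$\mu\ge4$. So $v$ is simple, hence embedded by (d) and regular by (c). This is again case (2).
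\end{proof}

\subsection{One torus}

Let $\Lambda$ be a single torus, which we identify with $\cT_B$, where $a\le B\le A$.
Choose $J_0\in\cJ(\Lambda)$ preserving the splitting $TS^2\oplus TS^2$. The hemispheres with
boundary on $\Lambda$ are then $J_0$-planes $u^\pm_{0,c}$ asymptotic to $\gamma^\pm_c$.
Given a path $J_t$ in $\cJ(\Lambda)$, call a time $\tau$ \emph{good} if these extend to
continuous families of embedded $J_t$-planes $u^\pm_{t,c}$, asymptotic to $\gamma_c^\pm$,
for $(t,c)\in[0,\tau]\times S^1$.

\begin{lem}\label{l:pos}
If $\tau$ is good, then the planes $u^\pm_{\tau,c}$ are pairwise disjoint, and every
$J_\tau$-curve $v$ satisfies $\omega(v)\ge\frac a2\mu(v)$.
\end{lem}

\begin{proof}
Two of the planes have different asymptotic orbits, so their intersection number is independent
of $t$. It vanishes at $t=0$, and (d) gives the first claim.

For the second, choose $c$ such that neither $\gamma_c^+$ nor $\gamma_c^-$ is covered by an
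asymptotic orbit of $v$. Then $v$ misses small conical neighbourhoods $U^\pm$ of the
half-cylinders over $\gamma_c^\pm$, sufficiently close to $\Lambda$. The planes $u^\pm_{\tau,c}$
end in $U^\pm$. For small $\eta>0$, the cylinder $\{q_1=c,\ p_1=-\eta\}$ is holomorphic and runs
from $U^-$ to $U^+$. Truncate these three surfaces and join them inside $U^\pm$.

The result is a closed cycle in $M\setminus\Lambda$. Its class varies continuously with $t$,
and at $t=0$ it is $F_{\rm in}$. The cycle is holomorphic wherever it meets $v$, so
$v\cdot F_{\rm in}\ge0$. Using $p_1=\eta$ instead gives $v\cdot F_{\rm out}\ge0$.
Now apply \eqref{e:area}.
\end{proof}

\begin{prop}\label{p:one}
For every regular $J\in\cJ(\Lambda)$, there are smooth families $u_c^\pm$, $c\in S^1$, of pairwise
disjoint embedded $J$-planes in the classes $\beta_\pm$, asymptotic to $\gamma_c^\pm$.
Moreover, every $J$-curve satisfies $\omega\ge\frac a2\mu$.
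\end{prop}

\begin{proof}
Take a path from $J_0$ to $J_1=J$ which satisfies (b) for $t>0$. By (c), the map sending an
embedded plane in class $\beta_\pm$ to its parameters $(t,c)$ is a local homeomorphism.
So the good times form an open initial interval in $[0,1]$. Let $\tau>0$ be its supremum.

Apply Lemma \ref{l:break} to planes $u^\pm_{t_n,c_n}$ with $t_n\uparrow\tau$. In case (2), the
regular curve $v$ would persist to some good time $t<\tau$, contradicting Lemma \ref{l:pos}.
So such sequences always subconverge to embedded planes. The local homeomorphism property then
extends the families to $t=\tau$. Hence $\tau=1$ is good, and Lemma \ref{l:pos} applies.
\end{proof}

\subsection{Several tori}

\begin{proof}[Proof of Theorem \ref{t:fib}]
By (b), we can choose a regular $J\in\cJ(\bigcup\Lambda_i)$ such that all the $J_j^n$ are also
regular. Proposition \ref{p:one} gives two families of $J^n_j$-planes for each $j$ and $n$.

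\emph{Step 1: the planes are disjoint.}
Apply Lemma \ref{l:break} to a sequence of these planes with $n\to\infty$. In case (2), we would
get a $J$-plane $v$ with $\omega(v)<\frac a2\mu(v)$, asymptotic to some $\Lambda_i$. It misses a
neighbourhood of the other tori, so it is $J^n_i$-holomorphic for large $n$. This contradicts
Proposition \ref{p:one}. Thus there is no breaking, and for large $n$ the planes of $\Lambda_j$
stay away from the other tori and are $J$-holomorphic. Fix such an $n$.

The two planes $u_c^\pm$ of a torus close up to a cycle in class $F$. Since $F\cdot F=0$,
(d) shows that planes belonging to different tori are disjoint.

Each family defines an embedding of $S^1\times\C$. Indeed, the normal component of
$\partial_cu_c^\pm$ is a non-zero solution of a linear Cauchy--Riemann equation. A zero of it
would be isolated and of positive index, and would force nearby planes to intersect.

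\emph{Step 2: straightening} (cf.\ \cite[\S5]{DGI}).
By (c), close to $\Lambda_j$ its planes are graphs
\[
q_1=c+Q,\qquad p_1=p_2P\qquad(\pm p_2>0),
\]
where $P$ and $Q$ are functions of $(c,q_2,\log|p_2|)$ which tend to zero in $C^1$ as $p_2\to0$.
Multiply $P$ and $Q$ by a fixed cut-off function of $\log|p_2|+T$, so that they vanish for small
$|p_2|$. The restriction of $\omega$ to the new graphs is $(1+o(1))\,dp_2\wedge dq_2$ as
$T\to\infty$, and $c\mapsto c+Q$ remains a diffeomorphism.

For large $T$ we therefore obtain disjoint hypersurfaces $Y_j\cong S^1\times S^2$, foliated by
symplectic spheres in class $F$. Near $\Lambda_j$ we have $Y_j=\{p_1=0\}$. The torus $\Lambda_j$
cuts each sphere into two discs in the classes $\beta_\pm$, both of area $a$.

\emph{Step 3: the fibration.}
Choose a compatible almost complex structure on $M$ making all these spheres holomorphic.
Since $A\ge a$, for any such structure the holomorphic spheres in class $F$ are the fibres of a
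smooth fibration $\pi:M\to S^2$ \cite{Gr,Ab}. Then $Y_j=\pi^{-1}(\gamma_j)$ for disjoint embedded
circles $\gamma_j$, and $\Lambda_j$ is fibred over $\gamma_j$.

The fibres on the side $\{p_1<0\}$ of $Y_j$ are homologous in $M\setminus\Lambda_j$ to the cycle in
the proof of Lemma \ref{l:pos}, so they represent $F_{\rm in}$. Those on the other side represent
$F_{\rm out}$. Let $s$ be a section over the disc on the first side, with boundary on $\Lambda_j$.
Then $s\cdot F_{\rm in}=1$, $s\cdot F_{\rm out}=0$ and $\mu(s)=\mu^v(s)+2$, so \eqref{e:area} gives
$\cA=B_j$. The other disc is treated in the same way.
\end{proof}

\section{Constructions}\label{s:con}

Throughout this section $k\ge3$, $a\le B\le A$, and \eqref{e:main} holds. Fix $B'>B$ which also
satisfies \eqref{e:main}. We use a parameter $g<a/2$, and write $o(1)$ for quantities which tend
to zero as $g\to a/2$.

\subsection{Shearing}

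Take coordinates $(\theta,y)\in\R/\Z\times(-a,a)$ on $S^2_{2a}$, with $\sigma=d\theta\wedge dy$ and
$E=\{y=0\}$. Let $E_1$ and $E_2$ be the great circles on which $\theta\in\{0,\frac12\}$ and
$\theta\in\{\frac14,\frac34\}$, respectively.

Since $2a/g>4$, there is a smooth even function $h:\R/\Z\to[0,1]$ which vanishes near $0$, is
non-decreasing on $[0,\frac14]$, and satisfies
\[
h(\theta+\tfrac14)=1-h(\theta),\qquad |h'|<2a/g .
\]
We take $h$ to be piecewise affine outside an $o(1)$-neighbourhood of $\frac14\Z$.

\begin{lem}\label{l:shear}
For every smooth $f:S^2_{2A}\to[-g/2,g/2]$, there is $\Psi_f\in\Ham(M)$ with
\[
\Psi_f(z,\theta,0)=\big(\phi_f^{h(\theta)}(z),\ \theta,\ -f(z)h'(\theta)\big).
\]
\end{lem}

\begin{proof}
Take the time-one map of $f(z)h(\theta)$, cut off near $|y|=a$. Since $\max|fh'|<a$, the
trajectories starting on $\{y=0\}$ do not reach the cut-off.
\end{proof}

\subsection{Planar patterns}

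A \emph{pattern} is a graph in $S^2$ with $k$ vertices coloured $0$, $1$ or $2$, and $k-2$ further
trivalent vertices called \emph{gates}. Each edge joins a gate to a coloured vertex. Every gate is
joined to one vertex of each colour, always in the same cyclic order.

\begin{lem}\label{l:pattern}
There is a pattern in which vertices of colour $0$ have valence at most $2$, and those of colours
$1$ and $2$ have valence at most $4$. For $k=3,4$ there is one with a single vertex of each of the
colours $1$ and $2$.
\end{lem}

\begin{proof}
Start with a connected graph in $S^2$ having $k-2$ half-edges, some of which may dangle. Give its
vertices colour $1$. Put a vertex of colour $2$ in each face, and one of colour $0$ at the midpoint
of each edge and at the tip of each dangling half-edge. Put a gate on each half-edge, and join it
also to the face on its left. By Euler's formula this is a pattern.

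For $k=3,4$, use one vertex with $k-2$ dangling half-edges. In general, take $n\ge1$ parallel
circles, each carrying one vertex, and join consecutive vertices by edges. This gives $4n-2$
half-edges. In each polar cap we may add a dangling half-edge, or an edge to a new vertex.
So every number of half-edges $\ge2$ occurs, with the stated bounds on valence.
\end{proof}

Thicken the pattern as follows, with $\eta>0$ small.
\begin{itemize}
\item The vertices $j$ of colours $1$ and $2$ become disjoint closed discs $N_j$ of area $B'$,
called \emph{rooms}.
\item Each gate becomes a rectangle $[0,1]\times[-\eta,\eta]$ with area form $dt\wedge dx$.
Its bottom side lies on the boundary of its room of colour $1$, and its top side on that of colour $2$.
\item A vertex $v$ of colour $0$, together with its $m_v\le2$ gates, becomes a disc $D_v^\circ$ of
area $B-m_vg>0$. It is attached to each gate along the side $t=0$, and its corners are rounded.
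These discs are disjoint, and they meet the rooms only along the gates.
\end{itemize}
The total area is at most $kB'-(k-2)g$, which is less than $2A$ for $g$ close to $a/2$.
By Moser's theorem the picture can be realised in $S^2_{2A}$. In the interior of each room $N_j$
choose a disc $D_j$ of area $B$, and put
\[
\Lambda_j=\partial D_j\times E_i,\qquad\text{where $i$ is the colour of $j$.}
\]

By \emph{polar coordinates} on a room we mean $(t,r)\in\R/\Z\times[0,B']$, where $r$ is the area
outside a concentric circle and the area form is $dr\wedge dt$. Fix a collar of each room
extending the coordinates of its gates. We only use polar coordinates which, near the boundary,
differ from the collar coordinates by the cotangent lift of a reparametrisation of $t$.
Every reparametrisation is allowed.

Fix a non-decreasing function $\lambda$ on $[0,1]$, equal to $-g/2$ near $0$ and $g/2$ near $1$,
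with $\lambda'\le g+o(1)$. Let $v$ have colour $0$. In each adjacent room, choose polar coordinates
in which each gate of $v$ occupies, linearly, an arc of length $\frac12-o(1)$. Since
$2\max\lambda'=a+o(1)<B'$, they extend the gates of $v$ to disjoint rectangles
\[
[0,1]\times\{|x|\le\eta+\max\lambda'\}.
\]
Let $D_v$ be the union of $D_v^\circ$ with the regions $\{\eta\le x\le\eta+\lambda'(t)\}$.
It is a disc of area $B$. Choose $f_v:S^2_{2A}\to[-g/2,g/2]$ equal to $\lambda(t)$ near these
rectangles, and equal to $-g/2$ near the rest of $D_v$. Put
\[
\Lambda_v=\Psi_{f_v}(\partial D_v\times E).
\]

In a rectangle, $\phi_{f_v}^{h(\theta)}$ subtracts $h(\theta)\lambda'(t)$ from $x$. So each gate
of $v$ contributes two \emph{pieces} to $\Lambda_v$. Both have $y=-\lambda(t)h'(\theta)$, and they
are given by
\begin{equation}\label{e:piece}
x=-\eta-\lambda'(t)h(\theta)\qquad\text{and}\qquad x=\eta+\lambda'(t)\big(1-h(\theta)\big).
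\end{equation}
The first enters the room of colour $1$ only where $h>0$, hence away from $E_1$. The second enters
the room of colour $2$ only where $h<1$, hence away from $E_2$. The rest of $\Lambda_v$ lies over
$\partial D_v^\circ$. We conclude:

\begin{lem}\label{l:almost}
The $k$ tori $\Lambda_j$, $\Lambda_v$ are Hamiltonian isotopic to $\cT_B$. They are pairwise
disjoint, except that distinct $\Lambda_v$ may meet over the interiors of the rooms.
\end{lem}

For $k=3,4$ this is already enough.

\begin{prop}\label{p:34}
Let $2A=2B+C$. If $k=3$, then $\cL_0$ can be moved off $\cL$. If $k=4$, then $\cL$ is displaceable.
\end{prop}

\begin{proof}
Use the pattern with two rooms. Each room has at most two gates, so we may use the same polar
coordinates for all $v$. All the rectangles are then disjoint, hence so are the tori, and a single
function $f$ serves for all $v$.

The union of the two $\Lambda_j$ is Hamiltonian isotopic to $\cL$. Indeed, the product of a bump
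function around $D_j$ with a height function on $S^2_{2a}$ rotates $E_i$ to $E$ over $D_j$.
For $k=4$, the union of the two $\Lambda_v$ is the image under $\Psi_f$ of a product link isotopic
to $\cL$.
\end{proof}

\subsection{Stacking the pieces}

For larger $k$ a room may have four gates, and their rectangles need not fit side by side.
We separate the pieces using two theorems of Gromov \cite{Gr}; see
\cite[Theorems 9.4.2 and 9.5.2]{McS}.
\begin{enumerate}
\item[(G1)] Let $X$ be a connected symplectic four-manifold without exceptional spheres. Suppose that
the complement of a compact set in $X$ is identified symplectically with the complement of a compact
star-shaped set $V\subset\R^4$. Then there is a symplectomorphism $X\to\R^4$ which agrees with the
identification outside any prescribed neighbourhood of $V$.
\item[(G2)] Every compactly supported symplectomorphism of an open star-shaped subset of $\R^4$ is
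generated by a compactly supported Hamiltonian.
\end{enumerate}

\begin{lem}\label{l:stack}
Let $N$ be a room of colour $i$, let $\D$ be an open hemisphere bounded by $E_i$, and put
$P=\operatorname{int}N\times\D$. For $g$ close to $a/2$, there are compactly supported Hamiltonian
diffeomorphisms $\psi_v$ of $P$ such that the sets $\psi_v(\Lambda_v\cap P)$ are pairwise disjoint.
\end{lem}

\begin{proof}
The substitution $t\mapsto1-t$, $\theta\mapsto\theta+\frac14$ exchanges the two forms of
\eqref{e:piece}. So we may assume that $i=1$ and $\D=\{0<\theta<\frac12\}$.

\emph{Step 1: round coordinates.}
We identify $\D$ with the round disc of area $a$, with coordinates $s=\pi|w|^2$ and
$\varphi\in\R/\Z$. On the two halves $\pm(\theta-\frac14)>0$, consider the area-preserving maps
\[
s=4a\,|\theta-\tfrac14|,\qquad\varphi=y/4a\quad\text{and}\quad\varphi=\tfrac12-y/4a,\text{ respectively}.
\]
The pieces project into the set $\{|y|\le g|h'|/2\}$. Near $\theta=\frac14$ this set is just the arc
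$y=0$, and its two complementary regions have equal area. So by Moser's theorem there is a symplectic
identification which is given by these formulae on this set, and which takes $\{y=0\}$ to a diameter.

On this set $h$ becomes a radial function $\bar h(s)$ of compact support. It satisfies
$\bar h=1-s/a+o(1)$ and $-1/2<g\bar h'\le0$, and it is affine for $o(1)\le s\le a-o(1)$.
Compose the identification with $\phi_{\bar h}^{g/2}$. In any polar coordinates on $N$, the piece
belonging to a gate $I=[t_0,t_1]$ is then
\begin{equation}\label{e:susp}
\Big\{(t,r,w):\ t\in I,\ \ r=\rho(t)\bar h(w),\ \ w\in\phi_{\bar h}^{\int_{t_0}^t\rho}(\alpha)\Big\},
\end{equation}
where $\alpha$ is the horizontal diameter, $\rho\ge0$ and $\int_I\rho=g$.
Formula \eqref{e:susp} makes sense for all the gates at once in the abstract collar
$\R/\Z\times[0,\infty)\times\D$, with form $dr\wedge dt+\sigma$. There the pieces are disjoint.
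Adding dummy gates if necessary, we assume that there are four.

\emph{Step 2: a graph containing the pieces.}
Fix $\delta>0$ with $3\delta<B'-a$, small compared with $a$. The next two choices are made before $g$.
Moser's theorem, applied to finitely many nested discs, gives a compactly supported area-preserving
diffeomorphism $\vartheta$ of $\D$ which maps $\{s\le a/2-\delta\}$ into the open upper half-disc,
with $s\circ\vartheta\le2s+\delta$ on this set. Let $\chi:\D\to[0,1]$ be compactly supported in the
open upper half-disc and equal to $1$ on $\vartheta(\{s\le a/2-\delta\})$. By cutting off
logarithmically near $s=0$, we arrange that $s\,\partial_s\chi\le\delta/a$.

Choose a compactly supported radial function $K$ with $-\frac12\le K'\le0$, such that $K'=-\frac12$ on
a round disc $\D'$ containing the supports of $\bar h$, $\vartheta$ and $\chi$. Then
$g\bar h\le K\le(a-s)/2$, and $\phi^1_K$ is a half-turn on $\D'$. Let $\rho^*\ge0$ be supported in the
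four gaps between the gates, with integral $1$ on each. Start the circle at the beginning of a gate,
and let $\phi_t$ be the flow of
\[
H^0_t=\rho(t)\bar h+\rho^*(t)(K-g\bar h).
\]
Define
\[
H_t=H_t^0-\rho(t)\,(\bar h\chi)\circ\phi_t^{-1}\ \ge0 .
\]
At the start of each gate, $\phi_t$ is a power of $\phi_K^1$ and so preserves $\alpha\cap\D'$.
As $\chi$ vanishes on $\alpha$, the pieces lie on the graph $\{r=H_t(w)\}$. The time-one map of $H$ is
$\phi_K^4\circ\phi_G^{-1}$, where $G=4g\bar h\chi$.

\emph{Step 3: a lower graph with the same time-one map.}
The map $\phi_K^4$ is the identity on $\D'$, so it commutes with $\vartheta$. Hence $\phi^1_H$ is also
the time-one map of the path
\[
\vartheta\circ\phi_{4K}^t\circ\phi^{-t}_{G\circ\vartheta}\circ\vartheta^{-1}.
\]
Its Hamiltonian $H'$ is periodic in $t$ and has the same maximum as $4K-G\circ\vartheta$.
For $s\ge a/2-\delta$, the latter function is at most $a+2\delta$. For $s\le a/2-\delta$, it is at most
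\[
2(a-s)-2(a-2s-\delta)+o(1)\le a+o(1).
\]
Thus $H'<B'$.

Put $\gamma_t=\phi_{H'}^t\circ(\phi_H^t)^{-1}$. This is a loop, and
\[
(t,r,w)\mapsto\big(t,\ r+H'_t(\gamma_tw)-H_t(w),\ \gamma_tw\big)
\]
is a symplectomorphism which takes the graph of $H$ to that of $H'$ and is the identity near
$\partial\D$. Use it to glue the part $\{0\le r\le H\}$ of the abstract collar to the domain
\[
\{\pi|z|^2=B'-r\le B'-H'_t(w)\}\subset\C\times\D .
\]
The result is a contractible symplectic manifold $X$ containing disjoint copies of all the pieces.
Near its boundary, $X$ is identified with $N\times\D$.

\emph{Step 4: comparison with the given pieces.}
Fix $v$, and use the polar coordinates chosen for $v$, so that $\rho\le a+o(1)$ on its gates.
Let $H^v$ equal $H$ on these gates and zero elsewhere. On the gates, $H^v=\rho\bar h(1-\chi_t)$, where
$\chi_t=\chi\circ\phi_t^{-1}$. The function $\chi_t$ is a rigid rotation of $\chi$, because $\bar h$ and
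$K$ are affine on an annulus containing the support of $\chi$. Therefore
\[
H^v-s\,\partial_sH^v=\rho\big[(\bar h-s\bar h')(1-\chi_t)+\bar h\,s\,\partial_s\chi_t\big]
\le a+\delta+o(1)<B' .
\]
This says that $W_v=\{\pi|z|^2\le B'-H^v_t(w),\ s\le a\}$ is strictly star-shaped in $\R^4$.

Attach the exterior of the polydisc $N\times\D\subset\R^4$ to $X$. The resulting manifold contains a
neighbourhood of $\{0\le r\le H^v\}$. So outside a compact set it is identified with the complement of a
slightly shrunken copy of $W_v$. By (G1) there is a symplectomorphism $\Phi_v:X\to N\times\D$ which is the
given identification near the boundary and on $\{0\le r\le H^v\}$. In particular, $\Phi_v^{-1}$ takes
$\Lambda_v\cap P$ to the pieces of $v$ in $X$.

Fix one of these maps and call it $\Phi$. The maps $\psi_v=\Phi\circ\Phi_v^{-1}$ have compact support in
$P$, and they are Hamiltonian by (G2). They make the sets $\Lambda_v\cap P$ disjoint.
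\end{proof}

\section{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{t:pack}]
Suppose that $k$ disjoint Hamiltonian images of $\cT_B$ exist, and apply Theorem \ref{t:fib}.
The fibres are simply connected, so $\pi$ has a section which lies on $\Lambda_j$ over each $\gamma_j$.
Computing with this section shows that $\cA$ is additive over regions bounded by the $\gamma_j$, with
total $2A$.

Let $D_j$ be a disc bounded by $\gamma_j$ with $\cA(D_j)=B$. By Proposition \ref{p:area}, the annulus
between any two of the circles has $\cA>0$. If $D_i\subset D_j$, this annulus would have $\cA=0$.
If $D_i\cup D_j=S^2$, it would have $\cA=2B-2A\le0$. So the discs are pairwise disjoint, and their
complement $R$ is a sphere with $k$ holes. Proposition \ref{p:area} gives
\[
2A-kB=\cA(R)>-(k-2)a/2,
\]
which is \eqref{e:main}.

Conversely, assume \eqref{e:main}. For $k=2$, use two disjoint discs of area $B$ in $S^2_{2A}$.
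For $k\ge3$, take the tori of Lemma \ref{l:almost}, and apply Lemma \ref{l:stack} to every room and both
of its hemispheres. The sets $P$ are pairwise disjoint and miss the tori $\Lambda_j$. Over the interiors
of the rooms, the $\Lambda_v$ lie in their union. So the resulting $k$ tori are disjoint, and each is
still Hamiltonian isotopic to $\cT_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:link}]
If $a>B$, Lemma \ref{l:probe} displaces $\cL$, and so also moves each component off $\cL$.
Suppose that $a\le B$. With $2A=2B+C$, inequality \eqref{e:main} reads $a>2(B-C)$ for $k=3$, and
$a>2B-C$ for $k=4$. Moving a component off $\cL$ produces three disjoint Hamiltonian images of $\cT_B$,
and displacing $\cL$ produces four. So the respective inequalities are necessary, by
Theorem \ref{t:pack}. They are sufficient by Proposition \ref{p:34}.
\end{proof}

\begin{rmk}
The proof of the obstruction gives $kB<2A+(k-2)D$, where $D$ is the defect of $\zeta$. Comparing with the
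construction shows that $D$ is exactly $a/2$, a quarter of the area of the sphere. Up to normalisation,
$\zeta$ is the Calabi quasimorphism of Entov and Polterovich \cite{EP}. See \cite{KS} for this
identification, and \cite{EPZ,KS} for earlier upper bounds on the defect obtained from the quantum product.
\end{rmk}

\end{document}
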